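\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\let\epsilon=\varepsilon
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\tv}{d_{\mathrm{TV}}}
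\newcommand{\iprod}[1]{\langle#1\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\rk}{rk}
\newcommand{\algbox}[1]{\begin{center}\fbox{\begin{minipage}{0.92\textwidth}#1\end{minipage}}\end{center}}

\title{Learning Arbitrary Product Mixtures over the Hypercube\\ in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every mixture of $k$ product distributions over $\{\pm1\}^n$ can be learned to total variation distance $\epsilon$ in time $n^{O(\log(k/\epsilon))}$. Nothing is assumed about incoherence, separation, rank or mixing weights. This answers a question of Feldman, O'Donnell and Servedio, which Schramm and Weitz had answered for incoherent, separated centers. The best previous bound for arbitrary mixtures was $(n/\epsilon)^{O(k^2)}$. Our exponent is optimal among statistical query algorithms whenever $\epsilon\ge 2^{-\sqrt k}$. For smaller $\epsilon$ we give an algorithm running in time $n^{O(k)}\poly(1/\epsilon)$, and we raise the statistical query lower bound from $n^{\Omega(\sqrt k)}$ to $n^{\Omega(k^{2/3})}$. Finally, we recover the parameters from exact moments in polynomial time, under a condition weaker than that of Schramm and Weitz.

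The main tool is a procedure that rounds a distribution to a short list of product distributions by sampling its sequence of conditional probabilities.
\end{abstract}

\section{Introduction}

Consider the following way to generate a point $x\in\{\pm1\}^n$. A hidden index $i\in[k]$ is chosen with probability $w_i$, and the bits of $x$ are then drawn independently, with means given by a vector $v_i\in[-1,1]^n$. The law $\cD$ of $x$ is a \emph{product mixture}. Its $k$ product distributions are the \emph{centers}, and the $v_i$ are the \emph{bias vectors}. We would like to learn $\cD$ from samples.

Feldman, O'Donnell and Servedio \cite{FOS08} did so in time $(n/\epsilon)^{O(k^3)}$, and asked how far the dependence on $k$ can be reduced. A parity on $\log k$ bits is a product mixture, so the natural target is $n^{O(\log k)}$. The usual route to such a bound is to decompose the tensors $\sum_iw_iv_i^{\otimes m}$. On the hypercube, however, only their multilinear entries can be observed. Schramm and Weitz \cite{SW15} showed how to fill in the other entries when the bias vectors span an incoherent subspace, and obtained a quasi-polynomial algorithm for incoherent, separated centers. For a general mixture the missing entries are not determined by $\cD$.

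In this paper we reach the target for all product mixtures. Our main algorithm completes no tensor. It reveals the coordinates one at a time and keeps a list of crude approximations to the centers. The list is good enough to fit a density, and the density is good enough to produce a new list of the same quality.

\subsection{Our Results}

Many different mixtures can define the same distribution. Without assumptions, the goal must therefore be to approximate $\cD$ itself, as in \cite{FOS08}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\cD$ be any mixture of at most $k$ product distributions over $\{\pm1\}^n$, and let $0<\epsilon<1/2$. Given $k$, $\epsilon$ and samples from $\cD$, one can find with probability $0.99$ a distribution $H$ with $\tv(\cD,H)\le\epsilon$, with time and sample complexity
\begin{enumerate}
\item $n^{O(\log(k/\epsilon))}$, or alternatively
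\item $n^{O(k)}\cdot\poly(1/\epsilon)$.
\end{enumerate}
Within the same time one can sample from $H$ and evaluate its probabilities.
\end{theorem}

Part 1 holds over any alphabet of size $q$, with $nq$ in place of $n$. It also applies when $\cD$ is not a mixture at all, and then the squared Hellinger error is at most twice that of the best mixture, plus $\epsilon$. See Theorem~\ref{thm:agnostic}.

The algorithm of part 1 uses its samples only to estimate expectations of bounded functions, so it is a statistical query (SQ) algorithm. Among these its exponent cannot be improved.

\begin{theorem}\label{thm:lower}
Let $k$ be larger than an absolute constant. Suppose that an SQ algorithm learns every mixture of at most $k$ product distributions over $\{\pm1\}^n$ to distance $\epsilon$, with probability $2/3$, using $T$ queries of tolerance $\tau$.
\begin{enumerate}
\item If $2^{-\sqrt k}\le\epsilon\le1/10$ and $n\ge\log_2^2(k/\epsilon)$, then $T/\tau^2\ge n^{\Omega(\log(k/\epsilon))}$.
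\item There is $\epsilon_k>0$ such that if $\epsilon\le\epsilon_k$ and $n\ge k^2$, then $T/\tau^2\ge n^{\Omega(k^{2/3})}$.
\end{enumerate}
\end{theorem}

We also improve the main theorem of \cite{SW15} in its own setting, where exact moments are given and the parameters are wanted. Incoherence is defined in Section~\ref{sec:inc}.

\begin{theorem}\label{thm:param}
Let $\cD$ have distinct bias vectors $v_1,\ldots,v_k$ and positive weights, and let $\Span\{v_i\}$ have dimension $r$ and incoherence $\mu$. Let $t\ge1$ be least such that the vectors $(1,v_i)^{\otimes t}$ are linearly independent. If
\[
2\cdot t\cdot\mu\cdot r<n,
\]
then, given $k$ and query access to the moments of $\cD$, the parameters can be recovered in time $\poly(n,k)$. For every $t$, the statement is false with $\le$ in place of $<$.
\end{theorem}

\begin{remark}
Theorem 1.1 of \cite{SW15} has two cases. The first assumes linear independence and $4\mu r<n$; here $t=1$. The second assumes that the vectors are dependent, that $|\iprod{v_i,v_j}|<(1-\eta)\|v_i\|\|v_j\|$ for $i\ne j$, and that $4L\mu r<n$, where $L=\log k/\log\frac1{1-\eta}$. It takes time $n^{O(L)}$. As observed there, the $v_i^{\otimes s}$ are independent for every integer $s\ge L$, by diagonal dominance. So $L>1$ and $t\le\lceil L\rceil\le2L$. Theorem~\ref{thm:param} thus covers both cases, in polynomial time.
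\end{remark}

\subsection{Prior Work}

Figure~\ref{fig:table} compares our algorithms with earlier ones.

\begin{figure}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|}
\hline
Reference & Runtime & Learns & Restrictions\\ \hline\hline
Feldman et al. \cite{FOS08} & $(n/\epsilon)^{O(k^3)}$ & distribution & none\\ \hline
Chen \& Moitra \cite{CM19} & $O_k\big((n/\epsilon)^{O(k^2)}\big)$ & distribution & none\\ \hline
Theorem~\ref{thm:main} & $n^{O(\min\{\log(k/\epsilon),\,k\})}\poly(1/\epsilon)$ & distribution & none\\ \hline\hline
Schramm \& Weitz \cite{SW15} & $n^{O(L)}$ & parameters & $4L\mu r<n$\\ \hline
Theorem~\ref{thm:param} & $\poly(n,k)$ & parameters & $2t\mu r<n$\\ \hline
\end{tabular}
\caption{Learning a mixture with $k$ centers over $\{\pm1\}^n$. The last two rows assume exact moments. The row for \cite{SW15} shows the linearly dependent case.}
\label{fig:table}
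\end{figure}

To our knowledge, the fastest previous algorithm for arbitrary mixtures is that of Chen and Moitra \cite{CM19}. For mixtures of subcubes, where all biases lie in $\{0,\pm1\}$, they achieve $k^{O(k^3)}n^{O(\log k)}\poly(1/\epsilon)$. They also prove an SQ lower bound of $n^{\Omega(\sqrt k)}$ for $\epsilon\le k^{-c\sqrt k}$, which is consistent with Theorem~\ref{thm:main} because $\epsilon$ is so small. The lower bound $n^{\Omega(\log k)}$ comes from parities \cite{BFJ94}. For parameter recovery, Jain and Oh \cite{JO14} treated incoherent, linearly independent centers. Gordon et al.\ \cite{GJMRS24} need no incoherence, but assume that many coordinates each separate all the centers, and their cost is exponential in $k$.

Spherical Gaussian mixtures are better understood. They were learned in quasi-polynomial time in \cite{DK20}, in polynomial time for bounded means in \cite{DK24}, and recently in polynomial time for all means \cite{DD26}. These algorithms use non-multilinear moments of the means, which are not available here.

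\paragraph{Related Techniques.}
The outline of our main algorithm has two close predecessors. Bakshi et al.\ \cite{BBK25} learn the closest product state to a quantum state by sweeping through the qubits, keeping a cover of product states, and using low-weight approximations around it. They extend the cover by polynomial optimization, in time $n^{\poly(1/\epsilon)}$. Gatmiry, Kelner and Lee \cite{GKL25} learn Gaussian mixtures by alternating between warm starts and piecewise polynomial regression along a diffusion. Our fitting step is the greedy likelihood method of Lindsay \cite{Lin83} and Li and Barron \cite{LB99}. The identity behind our rounding step is the multiplicative decomposition from the theory of Hellinger processes \cite{JS03}. What is new is the use of that identity to extend the cover, together with a fitting guarantee that loses nothing from one coordinate to the next.

Choosing a well-conditioned set of $k$ coordinates, as in Section~\ref{sec:small}, goes back to \cite{FOS08,CM19}. Section~\ref{sec:param} combines the diagonal completion theorem of \cite{SCPW12} with an incremental choice of monomials as in \cite{CM19} and the classical method of multiplication matrices.

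\paragraph{Sample Complexity and Other Limitations.}
Unlike that of \cite{FOS08}, our hypothesis $H$ is not a mixture of $k$ centers. In part 1 of Theorem~\ref{thm:main} it is a mixture of squares of low-degree functions, and in part 2 it is a mixture of many product distributions. Our sample complexity is as large as our running time. For large alphabets this is unavoidable for SQ algorithms (Proposition~\ref{prop:alphabet}), but we do not know whether polynomially many samples and quasi-polynomial time suffice on the hypercube. As $\epsilon\to0$ with $k$ fixed, we only locate the exponent of $n$ between $k^{2/3}$ and $k$. We do not analyze sampling error in Theorem~\ref{thm:param}.

\subsection{Organization}
Section~\ref{sec:prelim} gives background and outlines the main algorithm. Section~\ref{sec:tools} develops its three ingredients, and Section~\ref{sec:learn} proves Theorem~\ref{thm:main}. Sections~\ref{sec:param} and~\ref{sec:lower} prove Theorems~\ref{thm:param} and~\ref{thm:lower}, and can be read independently of the rest.

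\subsection{Notation}
We assume $n\ge2$. A distribution on a finite set $\Omega$ is a vector in $\R^\Omega$. Squares, square roots, ratios and inequalities of such vectors are taken entrywise, and $\|\cdot\|$ is the Euclidean norm. We write $P_{\le j}$ for the marginal of $P$ on the first $j$ coordinates. On the hypercube, $x_S=\prod_{j\in S}x_j$, and $P_v(x)=\prod_j\frac{1+v(j)x_j}2$ is the product distribution with bias vector $v$. Running times count arithmetic operations on real numbers, including square roots.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hellinger Affinity}

The \emph{affinity} of two distributions is $A(P,Q)=\iprod{\sqrt P,\sqrt Q}$, and $1-A(P,Q)$ is their squared Hellinger distance. Affinity is multiplicative over product distributions and cannot decrease when we pass to marginals. It satisfies
\[
1-A(P,Q)\le\tv(P,Q)\le\sqrt{1-A(P,Q)^2},\qquad |A(P,H)-A(Q,H)|\le\|\sqrt P-\sqrt Q\|.
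\]
Given the input distribution $\cD$ and a hypothesis $H>0$, define the \emph{score} of a distribution $R$ by
\[
s_H(R)=\E_{x\sim\cD}\left[\frac{R(x)}{H(x)}\right].
\]
Scores can be estimated from samples, and they control affinities.

\begin{lemma}\label{lem:holder}
If $s_H(R)\le s$, then both $A(\cD,H)$ and $A(R,H)$ are at least $A(\cD,R)^2/\sqrt s$.
\end{lemma}
\begin{proof}
Write $\sqrt{\cD R}=(\cD R/H)^{1/4}\cdot(\sqrt{\cD H})^{1/2}\cdot R^{1/4}$. H\"older's inequality with exponents $4,2,4$ gives $A(\cD,R)\le s^{1/4}A(\cD,H)^{1/2}$. Since $s_H(R)=\sum_x\cD(x)R(x)/H(x)$ is symmetric in $\cD$ and $R$, the other bound follows in the same way.
\end{proof}

\subsection{Learning Product Mixtures}

We call a distribution on $[q]^n$ \emph{explicit} if we have a procedure that computes the probability of any prefix $(x_1,\ldots,x_j)$. This allows us to sample from it and to compute its conditional probabilities. The procedure must run within the time bound of the algorithm that produces it.

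\begin{problem}[Learning a Product Mixture]
Given samples from a mixture $\cD$ of at most $k$ product distributions on $[q]^n$, find an explicit distribution $H$ with $\tv(\cD,H)\le\epsilon$.
\end{problem}

Our approach is as follows. Suppose that, on the first $j-1$ coordinates, every center $P$ that matters has affinity at least $\beta=1/\poly(k/\epsilon)$ with some product distribution on a known list. This is a weak guarantee, but it places $\sqrt{P_{\le j}}$ very near a known subspace of dimension $(nq)^{O(\log(k/\epsilon))}$. We find a hypothesis $H$ against which no square of a unit vector in these subspaces has score much above $1$. By Lemma~\ref{lem:holder}, $H$ has noticeable affinity with each $P_{\le j}$, no matter what the other centers do. We then round $H$ to a new list with the same parameter $\beta$.

\subsection{Incoherence and Spanners}\label{sec:inc}

\begin{definition}
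A subspace $U\subseteq\R^n$ of dimension $r$ has \emph{incoherence} $\mu$ if $\|\proj_Ue_j\|^2\le\mu r/n$ for every standard basis vector $e_j$.
\end{definition}

Every finite family of vectors has a \emph{barycentric spanner}. This is a linearly independent subfamily that expresses every member with coefficients in $[-1,1]$. By Cramer's rule, any basis of maximum volume chosen from the family will do.

\section{Approximating, Fitting and Rounding}\label{sec:tools}

\subsection{Low-Degree Approximation around a Product Distribution}

Let $Q=Q_1\otimes\cdots\otimes Q_j$ be a product distribution on $[q]^j$. For each $l$, extend $b_{l,0}=\sqrt{Q_l}$ to an orthonormal basis $b_{l,0},\ldots,b_{l,q-1}$ of $\R^q$. For a string $\sigma\in\{0,\ldots,q-1\}^j$, put $b_\sigma=\bigotimes_lb_{l,\sigma_l}$, and let $|\sigma|$ be the number of nonzero symbols. Define
\[
W_d(Q)=\Span\{b_\sigma:|\sigma|\le d\}.
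\]
For $j\le n$ this space has dimension at most $(nq)^d$.

\begin{lemma}\label{lem:degree}
If $P$ is a product distribution with $A(P,Q)\ge\beta>0$, then some unit vector $\psi\in W_d(Q)$ satisfies $\|\psi-\sqrt P\|\le2^{-d/2}/\beta$.
\end{lemma}
\begin{proof}
The numbers $\iprod{\sqrt P,b_\sigma}^2$ form a product distribution on strings $\sigma$. Under it, $\sigma_l=0$ with probability $a_l^2$, where $a_l=A(P_l,Q_l)$. Therefore
\[
\E\,2^{|\sigma|}=\prod_l(2-a_l^2)\le\prod_la_l^{-2}\le\beta^{-2}.
\]
By Markov's inequality, the squared distance $\xi$ from $\sqrt P$ to $W_d(Q)$ is at most $2^{-d-1}\beta^{-2}$. The projection of $\sqrt P$ is nonzero because $\beta>0$, and we let $\psi$ be its normalization. Then $\|\psi-\sqrt P\|^2=2-2\sqrt{1-\xi}\le2\xi$.
\end{proof}

\subsection{Fitting a Hypothesis}

In this subsection $\cD$ is an arbitrary distribution. Let $\cC$ be a family of distributions, and suppose we know a distribution $H_0>0$ and a number $K\ge1$ with $R\le KH_0$ for all $R\in\cC$. Fix $0<\gamma\le1/3$. An \emph{oracle} for $\cC$ takes a hypothesis $H\ge\gamma H_0$, and returns $R\in\cC$ and a number $\hat s$ such that
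\[
s_H(R)\ge\hat s-\gamma\qquad\text{and}\qquad s_H(R')\le\hat s+\gamma\quad\text{for all }R'\in\cC.
\]

\algbox{\begin{algorithm}[Fitting]\label{alg:fit}
{\bf Input:} $H_0$, $K$, $\gamma$ and an oracle for $\cC$. {\bf Goal:} Make all scores small.
\begin{enumerate}
\item Set $H=H_0$ and $\theta=\gamma^3/(2K^2)$.
\item Call the oracle on $H$ to get $(R,\hat s)$. If $\hat s\le1+4\gamma$, stop.
\item Replace $H$ by $(1-\theta)H+\theta\big((1-\gamma)R+\gamma H_0\big)$, and return to step 2.
\end{enumerate}
{\bf Output:} $H$.
\end{algorithm}}

\begin{lemma}\label{lem:fit}
Algorithm~\ref{alg:fit} stops after at most $4K^2\gamma^{-4}\ln K$ updates. Its output satisfies $s_H(R)\le1+5\gamma$ for all $R\in\conv\cC$.
\end{lemma}
\begin{proof}
The second claim follows from the stopping rule and the linearity of $s_H$. For the first, note that $\gamma H_0\le H\le KH_0$ throughout. So the potential $\E_\cD\ln(H/H_0)$ starts at $0$ and never exceeds $\ln K$.

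In an update, put $Z=((1-\gamma)R+\gamma H_0)/H$. Then $0\le Z\le K/\gamma$ and $\E_\cD Z\ge(1-\gamma)(1+3\gamma)\ge1+\gamma$. Since $\ln(1+y)\ge y-y^2$ for $y\ge-1/2$, the potential grows by
\[
\E_\cD\ln\big(1+\theta(Z-1)\big)\ge\theta\gamma-\frac{\theta^2K^2}{\gamma^2}=\frac{\gamma^4}{4K^2}.\qedhere
\]
\end{proof}

When $\cC$ consists of squares of vectors from known subspaces, the oracle is an eigenvalue computation.

\begin{lemma}\label{lem:squares}
Let $\cD$ be a distribution on $[q]^j$. Suppose we are given subspaces of $\R^{[q]^j}$, of total dimension $D$, each with an orthonormal basis of rank-one tensors. With time and samples $\poly(j,q,D,1/\gamma,\log(1/\delta))$ we can find an explicit $H>0$ such that, with probability $1-\delta$, we have $s_H(\psi^2)\le1+5\gamma$ for every unit vector $\psi$ in any one of the subspaces.
\end{lemma}
\begin{proof}
Let $\cC$ be the family of these squares $\psi^2$, each of which is a distribution. Let $\phi_1,\ldots,\phi_D$ be all the basis vectors, and put
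\[
H_0=\frac1{2D}\sum_a\phi_a^2+\frac12q^{-j},\qquad K=2D.
\]
By Cauchy--Schwarz, $\psi^2\le KH_0$. On each subspace, $s_H(\psi^2)$ is the quadratic form with matrix entries $\E_\cD[\phi_a\phi_b/H]$. If $H\ge\gamma H_0$, then $|\phi_a\phi_b/H|\le K/\gamma$. By Hoeffding's inequality, polynomially many fresh samples estimate all entries to within $\gamma/(2D)$, and hence each matrix to within $\gamma/2$ in operator norm. For each estimated matrix, compute a unit vector whose value is within $\gamma/2$ of the top eigenvalue. Returning the best of these, with its estimated value, implements the oracle. Now apply Lemma~\ref{lem:fit}, with a union bound over the calls.

The output is a combination of the uniform distribution and polynomially many rank-one tensors $\phi_a\phi_b$. The sum of a rank-one tensor over all extensions of a prefix factors over the coordinates, so $H$ is explicit.
\end{proof}

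\subsection{Rounding to Product Distributions}

Let $H>0$ be an explicit distribution on $[q]^j$. Each point $y\in[q]^j$ determines a product distribution, whose factors are the predictions that $H$ makes while reading $y$:
\[
Q^y=\bigotimes_{l=1}^jH(\,\cdot\mid y_1,\ldots,y_{l-1}).
\]
The next lemma says that a few random choices of $y$ find any product distribution that overlaps $H$. The loss does not depend on the dimension.

\begin{lemma}\label{lem:round}
If $P$ is a product distribution with $A(P,H)\ge2\beta$, then $\Pr_{y\sim H}[A(P,Q^y)\ge\beta]\ge\beta^2$.
\end{lemma}
\begin{proof}
Let $a_l(y)=A\big(P_l,H(\,\cdot\mid y_{<l})\big)$. This is positive and depends only on $y_{<l}$, and $A(P,Q^y)=\prod_la_l(y)$. Define
\[
G(y)=\prod_{l=1}^j\frac{\sqrt{P_l(y_l)\,H(y_l\mid y_{<l})}}{a_l(y)}.
\]
For fixed $y_{<l}$, the $l$th factor sums to $1$ over $y_l$. Hence $G$ is a probability distribution, and
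\[
\sqrt{P(y)H(y)}=G(y)\cdot A(P,Q^y).
\]
Let $F=\{y:A(P,Q^y)\ge\beta\}$. By this identity, the points outside $F$ contribute at most $\beta$ to $A(P,H)$. So $\beta\le\sum_{y\in F}\sqrt{P(y)H(y)}\le\sqrt{H(F)}$, by Cauchy--Schwarz.
\end{proof}

\section{Learning Product Mixtures over the Hypercube}\label{sec:learn}

\subsection{The Quasi-Polynomial Algorithm}

Given $k$ and $\epsilon,\delta\in(0,1/2)$, set
\[
\alpha=\frac{\epsilon}{8\sqrt k},\quad\beta=\frac{\alpha^2}4,\quad\zeta=\frac{\alpha^2}8,\quad\gamma=\frac\epsilon{20},\quad d=\Big\lceil2\log_2\frac1{\beta\zeta}\Big\rceil,\quad N=\Big\lceil\beta^{-2}\ln\frac{2nk}\delta\Big\rceil.
\]

\algbox{\begin{algorithm}[Learning a Product Mixture Coordinate by Coordinate]\label{alg:main}
{\bf Input:} Samples from a distribution $\cD$ on $[q]^n$. {\bf Goal:} Approximate $\cD$.
\begin{enumerate}
\item Let $\cL_0$ contain the trivial distribution on zero coordinates.
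\item For $j=1,\ldots,n$:
\begin{enumerate}
\item Apply Lemma~\ref{lem:squares} to $\cD_{\le j}$ and the subspaces $W_d(Q)\otimes\R^q$, for $Q\in\cL_{j-1}$, with accuracy $\gamma$ and failure probability $\delta/(2n)$. Call the result $H_j$.
\item Draw $N$ independent points $y\sim H_j$, and let $\cL_j$ be the list of the corresponding product distributions $Q^y$.
\end{enumerate}
\end{enumerate}
{\bf Output:} $H=H_n$.
\end{algorithm}}

\begin{theorem}\label{thm:agnostic}
Let $\cD$ be any distribution on $[q]^n$, and let $\cM$ be any mixture of at most $k$ product distributions. Algorithm~\ref{alg:main} uses time and samples $(nq)^{O(\log(k/\epsilon))}\poly(\log(1/\delta))$. With probability $1-\delta$, its output satisfies
\[
A(\cD,H)\ge A(\cD,\cM)^2-\epsilon,\qquad\text{and so}\qquad1-A(\cD,H)\le2\big(1-A(\cD,\cM)\big)+\epsilon.
\]
\end{theorem}

\begin{proof}
In each round the total dimension is at most $Nq(nq)^d$, and $d=O(\log(k/\epsilon))$. This gives the bounds on time and samples.

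Write $\cM=\sum_iw_iP^i$, and let $I=\{i:A(\cD,P^i)\ge\alpha\}$. We prove by induction on $j$ that, unless an event of probability at most $j\delta/n$ occurs,
\begin{equation}\label{eq:inv}
\text{for every $i\in I$ there is $Q\in\cL_j$ with }A(P^i_{\le j},Q)\ge\beta.
\end{equation}
This is trivial for $j=0$. Assume it for $j-1$, and assume that step 2(a) of round $j$ succeeds. Fix $i\in I$. Apply Lemma~\ref{lem:degree} to $P^i_{\le j-1}$, and tensor the resulting vector with the square root of the $j$th factor of $P^i$. We obtain a unit vector $\psi_i$, in one of the subspaces of round $j$, with
\begin{equation}\label{eq:psi}
\Big\||\psi_i|-\sqrt{P^i_{\le j}}\Big\|\le\Big\|\psi_i-\sqrt{P^i_{\le j}}\Big\|\le\zeta.
\end{equation}
Taking marginals does not decrease affinity, so $A(\cD_{\le j},\psi_i^2)\ge\alpha-\zeta\ge\frac{63}{64}\alpha$. The score of $\psi_i^2$ against $H_j$ is at most $1+5\gamma\le5/4$. By Lemma~\ref{lem:holder} and \eqref{eq:psi},
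\[
A(P^i_{\le j},H_j)\ge A(\psi_i^2,H_j)-\zeta\ge\frac{(63/64)^2}{\sqrt{5/4}}\,\alpha^2-\frac{\alpha^2}8\ge\frac{\alpha^2}2=2\beta.
\]
By Lemma~\ref{lem:round}, step 2(b) fails to provide a suitable $Q$ for $i$ with probability at most $(1-\beta^2)^N\le\delta/(2nk)$. A union bound over $i\in I$ and step 2(a) completes the induction.

Now take the vectors $\psi_i$, $i\in I$, of round $n$. For $i\notin I$, let $\psi_i$ be any unit vector in one of the subspaces of that round. Put $R=\sum_iw_i\psi_i^2$, so that $s_H(R)\le1+5\gamma$. Entrywise, we have
\[
\sqrt\cM\le\Big(\sum_{i\in I}w_iP^i\Big)^{1/2}+\sum_{i\notin I}\sqrt{w_iP^i}\le\sqrt R+\Big(\sum_{i\in I}w_i\big(\sqrt{P^i}-\psi_i\big)^2\Big)^{1/2}+\sum_{i\notin I}\sqrt{w_iP^i},
\]
where the second step is the triangle inequality in $\R^I$. The middle term has norm at most $\zeta$. Taking inner products with $\sqrt\cD$ gives
\[
A(\cD,\cM)\le A(\cD,R)+\zeta+\alpha\sqrt k\le A(\cD,R)+\epsilon/4.
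\]
Thus $A(\cD,R)^2\ge A(\cD,\cM)^2-\epsilon/2$. By Lemma~\ref{lem:holder}, $A(\cD,H)\ge A(\cD,R)^2/\sqrt{1+\epsilon/4}\ge A(\cD,\cM)^2-\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
Apply Theorem~\ref{thm:agnostic} with $q=2$, $\cM=\cD$, and $\epsilon^2/2$ in place of $\epsilon$. Then $A(\cD,H)\ge1-\epsilon^2/2$, so $\tv(\cD,H)\le\epsilon$.
\end{proof}

\subsection{Very Small Error}\label{sec:small}

When $\log(1/\epsilon)$ is larger than $k$, it is better to give Algorithm~\ref{alg:fit} a different family $\cC$. We build it from second moments. Let $\cD=\sum_iw_iP_{v_i}$, and let $\hat M$ be any matrix whose off-diagonal entries satisfy $|\hat M_{lj}-\E_\cD[x_lx_j]|\le\tau$. For $B\subseteq[n]$, define
\[
U_B=\Span\{e_j,\ \hat Me_j:j\in B\}.
\]

\begin{lemma}\label{lem:subspace}
There is a set $B$ with $|B|\le k$ such that $w_i\cdot\mathrm{dist}(v_i,U_B)^2\le kn\tau$ for all $i$.
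\end{lemma}
\begin{proof}
Let $z_l=(\sqrt{w_i}\,v_i(l))_{i\le k}$, so that $\iprod{z_l,z_j}=\E_\cD[x_lx_j]$ for $l\ne j$. Let $B$ index a barycentric spanner of $z_1,\ldots,z_n$. Take a unit vector $u\perp U_B$, and put $g=\sum_lu_lz_l=(\sqrt{w_i}\iprod{u,v_i})_{i\le k}$. For $j\in B$ we have $u_j=0$ and $\iprod{u,\hat Me_j}=0$, so
\[
|\iprod{g,z_j}|=\Big|\sum_{l\ne j}u_l\big(\iprod{z_l,z_j}-\hat M_{lj}\big)\Big|\le\sqrt n\,\tau.
\]
By the spanner property, $|\iprod{g,z_l}|\le k\sqrt n\,\tau$ for every $l$. Hence $w_i\iprod{u,v_i}^2\le\|g\|^2=\sum_lu_l\iprod{g,z_l}\le kn\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
If $k>n$, then $2^n\le n^k$ and the empirical distribution suffices. So assume $k\le n$. Put $\gamma=\epsilon^2/10$, estimate $\hat M$ with $\tau=\gamma^2/(k^2n^3)$, and let
\[
\cC=\{P_v:v\in U_B\cap[-1,1]^n\text{ for some }B\text{ with }|B|\le k\}.
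\]

\emph{Approximation.} Take $B$ from Lemma~\ref{lem:subspace}, and put $\rho_i=\mathrm{dist}(v_i,U_B)$. The vector $v_i'=\proj_{U_B}(v_i)/(1+\rho_i)$ lies in the cube, and $\|v_i'-v_i\|_\infty\le2\rho_i$. Thus $R=\sum_iw_iP_{v_i'}\in\conv\cC$ satisfies
\[
\tv(\cD,R)\le n\sum_iw_i\rho_i\le n\sqrt k\cdot\sqrt{kn\tau}=\gamma.
\]
By Lemmas~\ref{lem:fit} and~\ref{lem:holder}, the output of Algorithm~\ref{alg:fit} has $A(\cD,H)\ge(1-\gamma)^2/\sqrt{1+5\gamma}\ge1-5\gamma$. So $\tv(\cD,H)\le\epsilon$. It remains to supply $H_0$ and the oracle.

\emph{The distribution $H_0$.} For each $B$, find by exhaustive search a barycentric spanner $J$ of the coordinate functionals on $U_B$. Then $|J|\le2k$, the restriction $v|_J$ parametrizes $v\in U_B$, and $\|v\|_\infty\le2k\|v|_J\|_\infty$. Consider the points $u\in U_B$ such that $\|u\|_\infty\le1+1/n$ and the entries of $u|_J$ are multiples of $1/(2kn)$ in $[-1,1]$. Let $\cG$ be the set of all vectors $\tilde u=u/(1+1/n)$ obtained in this way, over all $B$. Then $|\cG|=n^{O(k)}$ and $0\in\cG$.

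Every $v\in U_B\cap[-1,1]^n$ is within $1/n$ of such a $u$ in each coordinate. Hence $1\pm v(j)\le(1+1/n)(1\pm\tilde u(j))$, and $P_v\le3P_{\tilde u}$. We may therefore take $H_0$ to be the average of $P_{\tilde u}$ over $\cG$, and $K=3|\cG|$.

\emph{The oracle.} For $H\ge\gamma H_0$ and fixed $x$, the ratio $P_v(x)/H(x)$ lies in $[0,K/\gamma]$. It is a polynomial of degree at most $n$ in $v|_J$. Since $H\ge\gamma2^{-n}/|\cG|$, the logarithm of its Lipschitz constant on $U_B\cap[-1,1]^n$ is at most $\poly(n,\log(1/\gamma))$. By Hoeffding's inequality and a union bound over a net, $\poly(n,K,1/\gamma)$ fresh samples estimate all scores in $\cC$ to within $\gamma/3$. The failure probability can be made small enough for a union bound over the calls.

For each $B$, we maximize the estimated score over $U_B\cap[-1,1]^n$ to within $\gamma/3$. To do so, we bisect first on the value and then on the entries of $v|_J$, and scale the resulting point slightly toward $0$ to make it feasible. This takes $\poly(n,\log(1/\gamma))$ feasibility tests. Renegar's algorithm \cite{Ren92} decides whether $s$ polynomial inequalities of degree at most $n$ in $m$ variables have a real solution using $(sn)^{O(m)}$ operations. Here $s=O(n)$ and $m\le2k$. Returning the best point over all $B$ implements the oracle, and the total cost is $n^{O(k)}\poly(1/\epsilon)$.
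\end{proof}

\section{Recovering the Parameters from Multilinear Moments}\label{sec:param}

In this section the moments $\E_\cD[x_S]$ are exact and can be queried one at a time. We treat one semidefinite program and one simultaneous diagonalization as exact polynomial-time primitives, as \cite{SW15} does with matrix completion. The saving over \cite{SW15} comes from computing only the few tensor entries that are needed.

Let $U=\Span\{v_i\}$. Put $y_0=\one\in\R^k$ and $y_j=(v_1(j),\ldots,v_k(j))$. We multiply vectors in $\R^k$ entrywise, write $y_S=\prod_{j\in S}y_j$, and use the inner product $\iprod{f,g}_w=\sum_iw_if_ig_i$. For disjoint sets we have $\iprod{y_S,y_{S'}}_w=\E_\cD[x_{S\cup S'}]$. Let $\cP_s$ be the span of all products of $s$ vectors from $y_0,\ldots,y_n$, with repetition allowed. The parameter $t$ in Theorem~\ref{thm:param} is the least $s\ge1$ with $\cP_s=\R^k$.

We use two known results.
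\begin{itemize}
\item (Saunderson et al.\ \cite{SCPW12}.) Let $M\succeq0$ have column space $U$, with $\|\proj_Ue_j\|^2<1/2$ for all $j$. Then $M$ is the unique matrix of minimum trace among positive semidefinite matrices with the same off-diagonal entries.
\item (Edmonds \cite{Edm65}.) A matroid on $E$ has $m$ disjoint bases if and only if $m(\rk E-\rk(E\setminus X))\le|X|$ for all $X\subseteq E$. Such bases can be found in polynomial time.
\end{itemize}
Since $\mu r/n<1/2$, the first result recovers $\sum_iw_iv_iv_i^\top$, and hence $U$. The linear relations among $y_1,\ldots,y_n$ are the vectors of $U^\perp$, so we know all of them.

\begin{lemma}\label{lem:bases}
If $2s\mu r<n$, then for every $j\in[n]$ we can find disjoint sets $B_1,\ldots,B_{2s}\subseteq[n]\setminus\{j\}$, each indexing a basis of $\Span\{y_1,\ldots,y_n\}$.
\end{lemma}
\begin{proof}
Consider the matroid of $y_1,\ldots,y_n$, which has rank $r$. Let $E=[n]\setminus\{j\}$, $X\subseteq E$ and $X'=X\cup\{j\}$. The vectors of $U$ supported on $X'$ form a subspace $U'$ of dimension $r-\rk(E\setminus X)$. Moreover,
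\[
\dim U'=\sum_{l\in X'}\|\proj_{U'}e_l\|^2\le\sum_{l\in X'}\|\proj_Ue_l\|^2<\frac{|X|+1}{2s}.
\]
By integrality, $2s(r-\rk(E\setminus X))\le|X|$. Taking $X=\emptyset$ shows that $\rk E=r$, and Edmonds' theorem applies.
\end{proof}

\begin{lemma}\label{lem:entry}
Suppose that $2s\mu r<n$. Let $f$ and $f'$ be given products of $s$ vectors from $y_0,\ldots,y_n$, and let $0\le j\le n$. Then $\iprod{f,y_jf'}_w$ can be computed in time $\poly(n,k)$.
\end{lemma}
\begin{proof}
Take disjoint bases $B_1,\ldots,B_s,B_1',\ldots,B_s'$ that avoid $j$. For $a=0,\ldots,s$ we construct a family $\cS_a$ of subsets of $B_1\cup\cdots\cup B_a$ such that $\{y_S:S\in\cS_a\}$ is a basis of $\cP_a$. We also find the expansion, in this basis, of the product of the first $a$ factors of $f$. In parallel we do the same for $f'$, with the primed sets. We start from $\cS_0=\cS_0'=\{\emptyset\}$.

Given $\cS_{a-1}$, let $\cS^+$ consist of the sets $S$ and $S\cup\{l\}$, for $S\in\cS_{a-1}$ and $l\in B_a$. Every $y_l$ is a known combination of $y_0$ and the vectors indexed by $B_a$. So $\cS^+$ spans $\cP_a$, and we can expand the product of the first $a$ factors of $f$ over it. Define $\cS'^+$ in the same way.

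The matrix $(\iprod{y_S,y_{S'}}_w)$, with $S\in\cS^+$ and $S'\in\cS'^+$, consists of moments of $\cD$ and has at most $k(n+1)$ rows and columns. Both families span $\cP_a$, and the inner product is positive definite. Hence the linear relations among the rows are exactly those among the $y_S$, and likewise for the columns. Gaussian elimination gives $\cS_a$, $\cS_a'$ and the two expansions.

At the end, $\iprod{f,y_jf'}_w$ is a known combination of at most $k^2$ moments $\E_\cD[x_{S\cup\{j\}\cup S'}]$, where $\{j\}$ is omitted if $j=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
For $s=1,2,\ldots$ we build a basis of $\cP_s$ consisting of products. Multiply the basis of $\cP_{s-1}$ by $y_0,\ldots,y_n$, compute the Gram matrix by Lemma~\ref{lem:entry}, and keep a maximal independent subset. The basis reaches size $k$ at $s=t$, and we then orthonormalize it. By Lemma~\ref{lem:entry} again, we can compute in this basis the coordinates of $\one$ and the symmetric matrix of each operator $f\mapsto y_jf$ on $\R^k$.

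These operators commute. Since the $v_i$ are distinct, their joint eigenspaces are the $k$ coordinate axes. The unit eigenvector $\pm e_i/\sqrt{w_i}$ has eigenvalues $v_i(1),\ldots,v_i(n)$, and its inner product with $\one$ is $\pm\sqrt{w_i}$. Simultaneous diagonalization therefore gives all the parameters.

For sharpness, take $k=t+1$, $n=2t$ and $v_i=a_i\one$, with $-1<a_1<\cdots<a_k<1$. Then $\mu=r=1$ and $\dim\cP_s=\min\{s+1,k\}$, so $2t\mu r=n$. The distribution is determined by the $2t$ numbers $\sum_iw_ia_i^s$, for $1\le s\le2t$, while the parameters range over an open subset of $\R^{2t+1}$. By invariance of domain, two different choices give the same distribution.
\end{proof}

\section{Statistical Query Lower Bounds}\label{sec:lower}

A statistical query is a function $f$ with values in $[-1,1]$, and it is answered by any number within $\tau$ of $\E_\cD f$. Our hard instances are the noisy parities $\cN_{S,\rho}(x)=2^{-n}(1+\rho x_S)$. The task is to write them with few centers. Chen and Moitra \cite{CM19} raised this question, and showed that moments up to order $\Omega(\sqrt k)$ can be made to match those of the uniform distribution. Part 2 below achieves that order with a larger signal $\rho$, and part 3 improves the order to $\Omega(k^{2/3})$.

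\begin{proposition}\label{prop:parity}
Let $|S|=d\ge1$. Then $\cN_{S,\rho}$ is a mixture of at most
\begin{enumerate}
\item $2^{d-1}$ product distributions, for $\rho=1$;
\item $(d+1)^2$ product distributions, for $\rho=2^{1-2d}$;
\item $dm+1$ product distributions, for some $\rho=\rho(d,m)>0$, if $m\ge3$ and $d\le\binom{m-1}2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The coordinates outside $S$ are uniform, so we may assume $S=[n]=[d]$. For part 1, use point masses.

\emph{Part 2.} For $0\le l\le d$, put $t_l=\cos(\pi l/d)$ and $c_l=1/\prod_{l'\ne l}(t_l-t_{l'})$. By Lagrange interpolation, $\sum_lc_lf(t_l)$ is the coefficient of $t^d$ in $f$ whenever $\deg f\le d$. Hence $\sum_lc_lP_{t_l\one}(x)=2^{-d}x_{[d]}$. The sign of $c_l$ is $(-1)^l$, which is the value of the $d$th Chebyshev polynomial at $t_l$. So $\sum_l|c_l|=2^{d-1}$.

A uniform bit is the average of bits with biases $t$ and $-t$. Splitting the bits in turn gives
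\[
P_0=2^{-d}P_{t\one}+\sum_{j=1}^d2^{-j}P_{(t,\ldots,t,-t,0,\ldots,0)},
\]
where $-t$ is in position $j$. Average this identity over $t=t_l$, with weights $2^{1-d}|c_l|$. This writes $P_0$ as a mixture of $(d+1)^2$ centers, in which $P_{t_l\one}$ has weight at least $\rho|c_l|$. Adding $\rho\sum_lc_lP_{t_l\one}$ keeps the weights nonnegative and yields $\cN_{[d],\rho}$.

\emph{Part 3.} We use three standard facts about a smooth complex projective plane curve $C$ of degree $m$; see \cite[Chapter 2]{GH78}. It is irreducible, of genus $g=\binom{m-1}2$. For an effective divisor $E$, the rational functions with poles bounded by $E$ form a space of dimension at most $\deg E+1$. Finally, for all $p\in C$ other than the finitely many Weierstrass points, no nonconstant rational function has its only pole at $p$, of order at most $g$.

Perturbing a product of real linear forms, we obtain a smooth real curve $C$ of degree $m$ that meets some real line $\ell_0$ in $m$ distinct real points. Choose a real non-Weierstrass point $p\in C$ close to one of them, and distinct real lines $\ell_1,\ldots,\ell_d$ through $p$ close to $\ell_0$. Each $\ell_j$ meets $C$ transversally in $m$ real points, and two of these lines share only $p$. We identify lines with linear forms. Let $X$ be the infinite set of real points of $C$ that lie on none of $\ell_1,\ldots,\ell_d$. Fix $z\in X$ and a real linear form $\ell$ with $\ell(p)\ne0$, and put
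\[
Y_j=\frac\ell{\ell_j}-\frac\ell{\ell_j}(z),\qquad Y_T=\prod_{j\in T}Y_j,\qquad\Phi(x)=(Y_T(x))_{\emptyset\ne T\subseteq[d]}.
\]
The function $Y_T$ has a pole of order exactly $|T|$ at $p$. Its other poles are simple and real. All the $Y_T$ with $T\ne\emptyset$ vanish at $z$ and have poles bounded by the divisor cut out by $\ell_1\cdots\ell_d$, which has degree $dm$. So $V=\Span\Phi(X)$ has dimension at most $dm$.

We claim that $\conv\Phi(X)=V$. If not, $\Phi(X)$ lies in a half-space of $V$. Then some real combination $F=\sum_Ta_TY_T$ is bounded below on $X$ without vanishing identically. A real function with a simple pole at a real point of $C$ is unbounded below on the real arc through that point. So the only possible pole of $F$ is $p$, with order at most $d\le g$. Thus $F$ is constant, and $F(z)=0$ gives a contradiction.

Next, a relation $\sum_Ta_TY_T=0$ that holds on $X$ holds on all of $C$. The order of the pole at $p$ then forces $a_{[d]}=0$. So the coordinate vector $e_{[d]}$ is orthogonal to $V^\perp$, and lies in $V$. By Carath\'eodory's theorem, $e_{[d]}=\sum_{i\le dm+1}w_i\Phi(x_i)$ for some points $x_i\in X$ and convex weights $w_i$.

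Put $v_i=\lambda\cdot(Y_1(x_i),\ldots,Y_d(x_i))$, where $\lambda>0$ is small enough that every $v_i$ lies in $[-1,1]^d$. Under $\sum_iw_iP_{v_i}$, the mean of $x_T$ is $0$ for every nonempty $T\ne[d]$, and $\lambda^d$ for $T=[d]$. This mixture is therefore $\cN_{[d],\lambda^d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We use the standard argument for parities \cite{BFJ94}. Suppose that the $\cN_{S,\rho}$ with $|S|=d$ are mixtures of at most $k$ centers, that $\rho>4\epsilon$, and that $n\ge d^2$. Fix the randomness of the algorithm, and answer each query by its mean under the uniform distribution. By Parseval's identity, these answers are valid for all but at most $T/\tau^2$ sets $S$. The distributions $\cN_{S,\rho}$ are at pairwise distance $\rho/2>2\epsilon$, so the output is $\epsilon$-close to at most one of them. Averaging over $S$ and the randomness gives
\[
T/\tau^2+1\ge\tfrac23\tbinom nd\ge\tfrac23n^{d/2}.
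\]

For part 1, let $d$ be the larger of $\lfloor\log_2k\rfloor+1$ and $\lfloor\frac12\log_2(1/\epsilon)\rfloor-1$. In the first case we use part 1 of Proposition~\ref{prop:parity}. In the second we use part 2, noting that $(d+1)^2\le k$ and $\rho\ge8\epsilon$. In both cases $\frac17\log_2(k/\epsilon)\le d\le\log_2(k/\epsilon)$.

For part 2, use part 3 of the proposition with $m=\lfloor k^{1/3}\rfloor$ and $d=\binom{m-1}2$, and take $\epsilon_k=\rho/5$.
\end{proof}

Finally, we show that over large alphabets a quasi-polynomial SQ algorithm needs quasi-polynomially small tolerance, which is the SQ analogue of sample size. The instance is a planted XOR formula, as in \cite{FPV18}.

\begin{proposition}\label{prop:alphabet}
Let $k=2^{d-1}$ and let $m$ be sufficiently large. An SQ algorithm with tolerance $m^{-d/4}$ that learns mixtures of $k$ product distributions on $[2m]^d$ to distance $1/10$, with probability $2/3$, must make $\exp(\Omega(\sqrt m))$ queries.
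\end{proposition}
\begin{proof}
Write the letters as pairs $(a,b)\in[m]\times\{\pm1\}$. For uniformly random $u_1,\ldots,u_d\in\{\pm1\}^m$, let $\cD_u$ be uniform on the strings with $\prod_jb_ju_j(a_j)=1$. Conditioning on the $d$ signs $b_ju_j(a_j)$ writes $\cD_u$ as a mixture of $k$ product distributions.

For a fixed query, the difference between its means under $\cD_u$ and under the uniform distribution is a polynomial of degree $d$ in $u$, with $L_2$ norm at most $m^{-d/2}$. By the hypercontractive tail bound \cite[Theorem 9.23]{OD14}, it exceeds $m^{-d/4}$ in absolute value with probability at most $\exp(-d\sqrt m/(2e))$. Also, $\tv(\cD_u,\cD_{u'})\le1/5$ forces $|\iprod{u_1,u_1'}|\ge3m/5$. So a fixed output is $1/10$-close to $\cD_u$ with probability $\exp(-\Omega(m))$. Answer the queries according to the uniform distribution, and take a union bound.
\end{proof}

\end{document}
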